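\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,longtable}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cb}{\mathrm{cb}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[Phase transitions with on-site dissipation]{Phase transitions of quantum lattice systems with on-site dissipation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study quantum lattice systems in which the interaction is a time independent Hamiltonian and the only dissipation is one fixed noise, acting separately on each qudit. We determine for which noises ergodicity can fail at strong coupling. In dimension $d\geq2$, an irreducible noise forces ergodicity for every finite range Hamiltonian if and only if it is unital. For each non-unital noise, spontaneous emission for instance, we construct a translation covariant commuting Hamiltonian for which, at all large couplings, several stationary states coexist and survive arbitrary small local perturbations. In four dimensions the same mechanism gives a self-correcting quantum memory. The proof rests on two general results. The first is a version of Toom's stability theorem for quantum Feller semigroups, which covers coherent perturbations and singular limits. The second states that Hamiltonians combined with any non-unital noise approximate every periodic finite range Lindblad dynamics.
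\end{abstract}

\maketitle

\section{Introduction}

In the Markov approximation, an open quantum lattice system evolves by a semigroup of unital completely positive maps whose generator is a sum of local Lindblad terms. Many physical models have a special structure. The spins interact through a Hamiltonian, while the environment acts on each of them separately. The generator is then
\begin{equation}\label{eq:model}
\mc L_g=ig\,[\mc K,\,\cdot\,]+\mc L_0,
\end{equation}
where $\mc K$ is a finite range Hamiltonian, $g$ is a coupling constant, and $\mc L_0$ is the sum of copies of a one-qudit generator $L_0$, which we call the noise.

Bertini, De Sole, Posta and Presilla \cite{BDPP} carried Liggett's perturbative criterion \cite{Li} over to this setting. If $L_0$ is self-adjoint for the GNS product of a faithful state and has a spectral gap, then for small $g$ the stationary state is unique and local observables relax exponentially. See \cite{MZ} for an earlier criterion of this type, and \cite{CLMP,MRSCT,RF} for related work on rapid mixing and its stability.

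Much less is known for large $g$. The non-ergodic examples in \cite{BDPP} come from classical spin systems and need jump operators that involve several sites. For \eqref{eq:model}, phase transitions have been predicted by mean field and numerical methods, and the fate of mean field multistability in finite dimension has been debated \cite{LGL,We,LSM}. We know of no rigorous example with the same noise on every spin.

Here we characterize the noises for which such a transition can occur. If the noise is irreducible and unital, that is, it preserves the trace state, then \eqref{eq:model} is ergodic for all $\mc K$ and $g$. This half follows from known entropy inequalities. Our main result is the converse. In dimension $d\geq2$, for \emph{every} non-unital noise there is a translation covariant $\mc K$ such that \eqref{eq:model} has several stationary states for all large $g$. These states persist under small perturbations of the generator, Hamiltonian or dissipative, with no symmetry required. In dimension four $\mc K$ can be chosen so that the system stores quantum information for a time that grows faster than any power of its size.

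The role of unitality is familiar for quantum circuits. Unital noise limits computation to logarithmic depth \cite{ABIN}. Non-unital noise can be used as a refrigerator, as shown by Ben-Or, Gottesman and Hassidim \cite{BGH}; see also \cite{SS}. Those schemes rely on an external agent who applies gates according to a schedule. Autonomous schemes rely instead on dissipation that is engineered, or that is much stronger on ancillas than on data. This is the case for dissipative simulation \cite{VWC,ZMC}, for dissipative memories \cite{PCC}, and for the recent two-dimensional memory of \cite{DST}. In \eqref{eq:model} neither resource is available.

The proof has two parts. The first is a stability theorem for dynamics that erode finite islands of defects. For stochastic errors this is Toom's theorem \cite{To}, see \cite{Gr} for continuous time. Its robustness under quantum perturbations is among the questions raised in \cite{RGK}. A coherent perturbation does not define a probability on histories, so we estimate transition amplitudes, in the spirit of \cite{TB,AGP}. We combine this with a renormalization in the style of \cite{GR,BG}. The outcome is a finite size criterion that tolerates a change of the Lieb--Robinson velocity. It can therefore be carried through a chain of singular limits.

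The second part provides that chain, and it uses the noise twice. The noise is the clock. A strong Hamiltonian keeps a group of auxiliary qudits fully mixed, by the averaging familiar from \cite{Da}. In a rotated frame, their noise events then apply a prescribed unitary to other qudits at Poisson times. The noise is also the entropy sink. A qudit that is depolarized very fast keeps a small bias from the non-unital noise, and many such qudits supply nearly pure ancillas, as in \cite{SV,BGH}.

The Hamiltonians we obtain are artificial and use many qudits per site. We make no claim about the specific models in \cite{LGL,We,LSM}, nor about the rate of convergence within a phase. The case $d=1$ remains open. In view of \cite{Ga}, we do not expect ergodicity to hold in general there.

\bigskip
\noindent{\bf Frequently used notation}

\begin{longtable}{ll}
$H=\bb C^n$ & Hilbert space of one qudit\\
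$L_0$, $\mc L_0$ & noise on one qudit, and its sum over all qudits\\
$\mc A$, $\mc A_X$ & quasi-local algebra, and algebra of the region $X$\\
$\tr$ & tracial state\\
$B(x,r)$ & ball for the sup norm $|\cdot|$\\
$\mc P_t$, $\mc P_t^\Lambda$ & infinite and finite volume semigroups\\
$\mc T$ & local decoder \eqref{eq:T}\\
$\Pi_x$, $D$ & defect projection at $x$, and set of defects\\
$N_t(A,B)$ & transition amplitude \eqref{eq:N}\\
$\Delta_k$, $T_k$, $\epsilon_k$ & mesh, time and error at level $k$ \eqref{eq:scales}\\
$D_k$, $\Pi^k_z$ & defects of level $k$, and their projections\\
$e_k$ & failure amplitude at level $k$ \eqref{eq:ek}
\end{longtable}

\section{Noisy qudits: results}

\subsection{One-qudit noise}

Let $H=\bb C^n$ with $n\geq2$. A \emph{noise} is a generator on $\mc B(H)$ of the form
\[
L_0=\sum_j\big(\ell_j^*[\,\cdot\,,\ell_j]+[\ell_j^*,\,\cdot\,]\ell_j\big).
\]
A Hamiltonian part would play no role, since it can be cancelled by one-site terms of the interaction. We write $L_0^\dagger$ for the dual action on density matrices. The noise is \emph{unital} if $L_0^\dagger(\ind)=2\sum_j[\ell_j,\ell_j^*]$ vanishes. It is \emph{irreducible} if only scalars commute with all the $\ell_j$ and $\ell_j^*$.

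\subsection{Finite range dynamics and their approximations}

A \emph{spin system} assigns a bounded number of qudits to each site of $\bb Z^d$. Let $\mc A_X$ be the algebra of the qudits in a finite set $X$ and $\mc A$ the quasi-local algebra. An \emph{extension} of $\mc A$ is a spin system obtained by adding qudits. It contains $\mc A$ as a subalgebra. On any spin system, $\mc L_0=\sum_yL^0_y$, where $L^0_y$ is the copy of $L_0$ acting on the qudit $y$.

A \emph{finite range generator} is a sum $\mc L=\sum_XL_X$. Here $L_X$ is a Lindblad generator on $\mc A_X$, possibly with a Hamiltonian part, $\sup_X\|L_X\|_\cb<\infty$, and $L_X=0$ if $\diam X>R$. We call $R$ the \emph{range} and
\[
J=\sup_{|X|\geq2}\|L_X\|_\cb
\]
the \emph{coupling}. One-site terms do not enter $J$. By \cite{NVZ,BDPP}, the semigroups $\mc P^\Lambda_t$ generated by $\sum_{X\subset\Lambda}L_X$ converge strongly, as $\Lambda\uparrow\bb Z^d$, to a quantum Feller semigroup $\mc P_t$. We write $\mu\mc P_t$ for the evolution of a state $\mu$.

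A generator is \emph{periodic} if it is covariant under the translations in a subgroup of finite index. Merging the sites of each period cell makes it translation covariant. An \emph{$(\epsilon,R)$-perturbation} of $\mc L$ is a generator $\sum_XL'_X$ of range at most $R$ with $\sup_X\|L'_X-L_X\|_\cb\leq\epsilon$. A \emph{finite depth circuit} is an automorphism of $\mc A$ composed of finitely many layers. Each layer is the conjugation by a product of unitaries whose supports are disjoint and of bounded diameter.

Let $\mc L$ be a finite range generator on $\mc A$. A sequence of finite range generators $\mc L^{(j)}$, each on its own extension of $\mc A$, \emph{approximates} $\mc L$ if their ranges and couplings are bounded uniformly in $j$ and, for every $T>0$,
\begin{equation}\label{eq:approx}
\lim_{j\to\infty}\ \sup\big\{\|\mc P^{(j)}_tf-\mc P_tf\|\,:\ t\leq T,\ f\in\mc A_X,\ \diam X\leq T,\ \|f\|\leq1\big\}=0 .
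\end{equation}
The one-site terms and the number of added qudits may diverge. Consider a class of finite range generators on extensions of a fixed spin system. We call it \emph{open} if, whenever $\mc L$ belongs to it and $\mc L^{(j)}$ approximates $\mc L$, also $\mc L^{(j)}$ belongs to it for large $j$. Finite intersections of open classes are open. As we check in Section~\ref{sec:loc}, an open class that contains $\mc L$ also contains all its $(\epsilon,R)$-perturbations, for $\epsilon$ small depending on $\mc L$ and $R$.

\subsection{Local decoders}\label{sec:dec}

Let $\mc D\simeq C(\Omega)$ be a commutative unital $C^*$-subalgebra of $\mc A$, and let $r\geq1$. Suppose that for each site $x$ we are given a projection $\Pi_x\in\mc D$ and a unital completely positive map $\Phi_x$, both localized in $B(x,r)$. Suppose also that $\Phi_xF=F\circ\phi_x$ for $F\in\mc D$, with $\phi_x\colon\Omega\to\Omega$. The \emph{defects} of $\omega\in\Omega$ are the points of $D(\omega)=\{x\colon\Pi_x(\omega)=1\}$. We call
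\begin{equation}\label{eq:T}
\mc T=\sum_{x\in\bb Z^d}(\Phi_x-\id)
\end{equation}
a \emph{local decoder} if there are $u_0,\dots,u_p\in\bb R^d$, with $p\geq1$ and $\sum_iu_i=0$, such that the following hold for all $\omega$, $x$, $z$.
\begin{itemize}
\item[(D1)] If $x\in D(\phi_z\omega)\setminus D(\omega)$, then for each $i$ there is $y\in D(\omega)\cap B(x,r)$ with $u_i\cdot(y-x)\geq\delta_{i,0}$.
\item[(D2)] If $x\in D(\phi_x\omega)$, then there is $y\in D(\omega)\cap B(x,r)$ with $u_0\cdot(y-x)\geq1$.
\end{itemize}
A state $\mu$ is \emph{defect free} if $\mu(\Pi_x)=0$ for all $x$.

The basic example is Toom's rule. Let $d\geq2$, put one qudit on each site, and fix a basis $|1\rangle,\dots,|n\rangle$ of $H$. Let $\mc D$ be the diagonal algebra. The map $\Phi_x$ measures the labels at $x$, $x-\mathrm e_1$ and $x-\mathrm e_2$. If the last two agree, it copies their value to $x$. For each label $s$ this is a local decoder, with
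\[
\Pi_x=\ind-|s\rangle\langle s|_x,\qquad u_1=\mathrm e_1,\quad u_2=\mathrm e_2,\quad u_0=-\mathrm e_1-\mathrm e_2 .
\]
Indeed, a defect appears at $x$ only if both $x-\mathrm e_1$ and $x-\mathrm e_2$ are defects, and it survives an update at $x$ only if at least one of them is.

\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $L_0$ be a noise.
\begin{enumerate}[(i)]
\item Assume that $L_0$ is unital and irreducible. There is $\gamma>0$ with the following property. For every $d\geq1$, every spin system, and every generator \eqref{eq:model} of finite range, there is $C$ such that
\[
\|\mc P_tf-\tr(f)\ind\|\leq C\,|X|\,e^{-\gamma t}\|f\|,\qquad f\in\mc A_X,\ t\geq0 .
\]
\item Assume that $L_0$ is not unital, and let $d\geq2$ and $\eta>0$. There are a spin system with $m$ qudits per site, a translation covariant finite range Hamiltonian $\mc K$ with commuting terms, mutually orthogonal local projections $F_1,\dots,F_n$, and $g_0>0$ with the following property. For each $g\geq g_0$, the generator \eqref{eq:model} has stationary states $\pi_1,\dots,\pi_n$ with
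\[
\pi_s(F_s)\geq1-\eta,\qquad s=1,\dots,n .
\]
For each $g\geq g_0$ and $R$ there is $\epsilon>0$ such that the same holds for all $(\epsilon,R)$-perturbations of $\mc L_g$.
\end{enumerate}
\end{theorem}

A noise that is not irreducible conserves a nontrivial projection, so uniqueness already fails for $\mc K=0$. Hence, for $d\geq2$, the stationary state of \eqref{eq:model} is unique for all finite range Hamiltonians if and only if $L_0$ is unital and irreducible.

Part (ii) follows from the next two results. The first is the stability theorem.

\begin{theorem}\label{thm:stab}
Let $\mc T$ be a local decoder and $\eta>0$. There is an open class $\mathfrak E$ containing $\mc T$ such that, for every $\mc L\in\mathfrak E$ and every defect free state $\mu$,
\[
\mu\mc P_t(\Pi_x)\leq\eta,\qquad x\in\bb Z^d,\ t\geq0 .
\]
\end{theorem}

The second says that generators of the form \eqref{eq:model} are dense, up to a local change of frame and a change of the time unit.

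\begin{theorem}\label{thm:dense}
Let $L_0$ be a non-unital noise, $d\geq1$, and $\mathfrak C$ an open class that contains a periodic generator. There are a periodic extension, a periodic finite depth circuit $\alpha$, a periodic family of one-site Hamiltonians $h_x$, and $\kappa>0$ such that, with $\mc K=\sum_x\alpha(h_x)$,
\[
\alpha^{-1}\circ\big(ig[\mc K,\,\cdot\,]+\kappa\mc L_0\big)\circ\alpha\in\mathfrak C\qquad\text{for all large $g$.}
\]
\end{theorem}

For instance, fix a periodic generator, $T>0$ and $\eta>0$. The generators for which the supremum in \eqref{eq:approx} is less than $\eta$ form an open class. Thus any periodic finite range Lindblad dynamics can be simulated, locally and for a finite time, by a commuting Hamiltonian and the given noise. By Theorem~\ref{thm:stab}, in the simulation of a decoder the defects stay rare for all time. The application to quantum memories is Theorem~\ref{thm:mem} below.

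\section{Noisy qudits: proofs}

\subsection{Locality}\label{sec:loc}

We use the Lieb--Robinson bound of \cite{NVZ}. We recall the argument because we need the constant to be independent of the one-site terms and of the local dimension.

\begin{lemma}\label{lem:LR}
There is $v$, depending only on $d$ and on upper bounds for the range and the coupling, such that for finite $Y\subset\Lambda$ and $f\in\mc A_Y$
\[
\|\mc P_tf-\mc P^\Lambda_tf\|\leq v\,|Y|\,\|f\|\,e^{vt-\dist(Y,\Lambda^c)} .
\]
The same bound holds on a torus.
\end{lemma}

\begin{proof}
All sets $X$, $X'$ below have diameter at most $R$. Let $c_X(t)$ be the supremum of $\|K\mc P_t^\Lambda f\|$ over the maps $K$ on $\mc A_X$ with $K\ind=0$ and $\|K\|_\cb\leq1$. Remove from the generator the terms with $|X'|\geq2$ that meet $X$. If $X\cap Y=\emptyset$, the evolution of $f$ under the remaining terms acts trivially on $X$. Duhamel's formula thus gives
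\[
c_X(t)\leq\|f\|\,\ind_{\{X\cap Y\neq\emptyset\}}+J\sum_{X'\cap X\neq\emptyset}\int_0^tc_{X'}(s)\,ds .
\]
By Gronwall's lemma, $\sum_Xe^{\dist(X,Y)}c_X(t)\leq C|Y|\|f\|e^{Ct}$. A second use of Duhamel's formula bounds $\|\mc P_tf-\mc P_t^\Lambda f\|$ by $J\int_0^t\sum_Xc_X(s)\,ds$, where $X$ runs over the sets meeting both $\Lambda$ and $\Lambda^c$. The claim follows.
\end{proof}

As a consequence, it suffices to prove \eqref{eq:approx} for the dynamics in boxes of a fixed size, uniformly in their position. In particular, by Duhamel's formula, $(\epsilon_j,R)$-perturbations of $\mc L$ with $\epsilon_j\to0$ approximate $\mc L$.

\subsection{Stability of local decoders}\label{sec:stab}

We fix a local decoder $\mc T$. In this subsection, constants depend only on the decoder unless we say otherwise. On $\mc D$ the semigroup generated by $\mc T$ is a classical process $\omega_t$, in which $\phi_x$ is applied when a rate one Poisson clock at $x$ rings. The next lemma can be read in a large finite volume, since its constants do not depend on the volume.

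\begin{lemma}\label{lem:base}
There are $\nu>0$, $\beta\geq2$ and $C$ such that the following holds for all $T\geq1$, $t\leq2T$, $x$, $i$ and $\omega_0$, outside an event of probability at most $Ce^{-T/4}$. If $x\in D(\omega_t)$, there is $y\in D(\omega_0)$ with $|y-x|\leq(\beta-1)T$ and $u_i\cdot(y-x)\geq0$. If $i=0$ and $t\geq T$, then in addition $u_0\cdot(y-x)\geq\nu T$.
\end{lemma}

\begin{proof}
Follow the defect backwards in time. Stay at $x$ until the most recent time at which the defect at $x$ was created or, if $i=0$, the clock at $x$ rang. At that time jump to the defect given by (D1) or (D2), and repeat until time zero. Each jump has length at most $r$ and increases $u_i\cdot x$ by at least $\delta_{i,0}$.

Each jump occurs at a ring within distance $2r$ of the current site. The expected number of possible sequences of $q$ jumps is therefore at most $(CT)^q/q!$. So there are at most $C'T$ jumps, except with probability $e^{-T}$. This fixes $\beta$.

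Let now $i=0$, $t\geq T$ and $q=\lceil\nu T\rceil$, and suppose that there are fewer than $q$ jumps. There are at most $C^q$ choices for the sequence of visited sites. For a fixed sequence, wait backwards in time for a ring at the first site, then for a ring at the second, and so on. The actual jumps come no later, in backward time, than these rings. Hence a sum of at most $q$ independent exponential variables exceeds $T$, which has probability at most $2^qe^{-T/2}$. Choose $\nu$ small.
\end{proof}

\subsubsection*{Amplitudes}

For a quantum Feller semigroup and projections $A$, $B$, set
\begin{equation}\label{eq:N}
N_t(A,B)=\|A\,\mc P_t(B)\,A\|^{1/2}=\|\mc P_t(B)^{1/2}A\| .
\end{equation}
This quantity is at most one and is monotone in both arguments. If $B\leq\sum_lB_l$, then $N_t(A,B)\leq\sum_lN_t(A,B_l)$. If $\sum_lE_l=\ind$ is a finite decomposition into orthogonal projections, then
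\begin{equation}\label{eq:CK}
N_{s+t}(A,B)\leq\sum_lN_s(A,E_l)\,N_t(E_l,B).
\end{equation}
To see this, write $\mc P_s=V^*\pi(\cdot)V$ in Stinespring form and put $S=\mc P_t(B)^{1/2}$. The left-hand side equals $\|\pi(S)VA\|$, which is at most $\sum_l\|SE_l\|\,\|\pi(E_l)VA\|$. In the same way, for a state $\mu$ and a projection $G$,
\begin{equation}\label{eq:state}
\mu\mc P_t(B)^{1/2}\leq N_t(G,B)+\mu(\ind-G)^{1/2}.
\end{equation}

\subsubsection*{Scales}

Put $U=\sum_i\|u_i\|_{\ell_1}$. Set $\sigma_0=\nu/2$ and $\sigma_i=-\nu/(4p)$ for $i\geq1$, so that $\sigma:=\sum_i\sigma_i=\nu/4>0$. Two more constants $a<b$ are fixed in the proof of Lemma~\ref{lem:hist}. Given a large integer $k_0$ and an integer $\Delta_{k_0}\geq2^{k_0}$, define for $k\geq k_0$
\begin{equation}\label{eq:scales}
T_k=\Delta_{k+1}=k^4\Delta_k,\qquad \bb L_k=\Delta_k\bb Z^d,\qquad\epsilon_k=\exp\big(-(3/2)^k\big).
\end{equation}
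Then $T_{k+1}=(k+1)^4T_k$ and $T_k\geq2^k$. For $\xi\subset\bb L_k$ let
\[
\xi^+=\big\{z\in\bb L_{k+1}\colon\ \diam\big(\xi\cap B(z,bk^2T_k)\big)>ak^2T_k\big\}.
\]
Starting from the set $D$ of defects, define
\[
D_{k_0}=\{z\in\bb L_{k_0}\colon\dist(z,D)\leq\Delta_{k_0}\},\qquad D_{k+1}=D_k^+ .
\]
We identify events on $\Omega$ with projections in $\mc D$, and write $\Pi_z^k$ for the event $z\in D_k$. By induction, $\Pi^k_z$ is localized in $B(z,T_k)$ and implies that this ball contains a defect.

For $y,z\in\bb L_k$, we say that $y$ is an \emph{$i$-parent} of $z$ at level $k$ if
\[
|y-z|\leq(\beta-k^{-1/2})\,T_k,\qquad u_i\cdot(y-z)\geq(\sigma_i+k^{-1/2})\,T_k .
\]
Let $G^k_{z,i}$ be the event that $D_k$ contains no $i$-parent of $z$. Let $G^k_z$ be the event that $B(z,2\beta T_k)$ contains no defect at all. Both are localized in $B(z,3\beta T_k)$. For a finite range generator on an extension of $\mc A$, set
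\begin{equation}\label{eq:ek}
e_k=\max\Big\{\sup_{z,\,i,\ T_k\leq t\leq2T_k}N_t(G^k_{z,i},\Pi^k_z),\ \sup_{z,\ t\leq T_k}N_t(G^k_z,\Pi^k_z)\Big\}.
\end{equation}
The class in Theorem~\ref{thm:stab} will be
\begin{equation}\label{eq:E}
\mathfrak E=\{\mc L\colon\ e_k<\epsilon_k\ \text{ for all }k\geq k_0\}.
\end{equation}

\subsubsection*{Histories}

Fix $k\geq k_0$, a centre $z\in\bb L_k$, and $1\leq Q\leq2(k+1)^4$. Let $Z=\bb L_k\cap B(z,3\beta T_{k+1})$. A \emph{history} is a sequence $(\xi_0,\dots,\xi_Q)$ of subsets of $Z$. Since $|Z|\leq Ck^{8d}$, there are at most $\Xi_k=\exp(k^{8d+5})$ histories.

Let $E_\xi$ be the event $D_k\cap Z=\xi$. Suppose that $t=Q\tau$ with $\tau\in[T_k,2T_k]$. By \eqref{eq:CK}, for projections $A,B\in\mc D$,
\begin{equation}\label{eq:sum}
N_t(A,B)\leq\sum_{\xi_0,\dots,\xi_Q}\ \prod_{j=1}^QN_\tau(E_{\xi_{j-1}},E_{\xi_j}),
\end{equation}
where the sum is restricted to $AE_{\xi_0}\neq0$ and $BE_{\xi_Q}\neq0$.

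A point $y\in\xi_j$, with $j\geq1$ and $|y-z|\leq3\beta T_{k+1}-\beta T_k$, is a \emph{fault at step $j$} if, for some $i$, it has no $i$-parent in $\xi_{j-1}$. In that case $E_{\xi_{j-1}}\leq G^k_{y,i}$ and $E_{\xi_j}\leq\Pi^k_y$, so the $j$-th factor in \eqref{eq:sum} is at most $e_k$. A history is \emph{tame} if all its faults occur at one step and form a set of diameter at most $k^2T_k$.

\begin{lemma}\label{lem:hist}
One can choose $a$, $b\geq a+5$, and integers $s_1=s_1(k)=O(k^2)$ so that the following hold when $k_0$ is large.
\begin{enumerate}[(i)]
\item If $Q=s_1$, the history has no faults, and $z\in\xi_Q$, then $\xi_0^+$ meets $B(z,T_k)$.
\item If the history is tame and $z\in\xi_Q^+$, then $\xi_0$ meets $B(z,(\beta Q+bk^2)T_k)$.
\item If in addition $Q=(k+1)^4$, then for each $i$ the set $\xi_0^+$ contains an $i$-parent of $z$ at level $k+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
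We measure lengths in units of $T_k$ and write $\sigma_{i,k}=\sigma_i+k^{-1/2}$, $\beta_k=\beta-k^{-1/2}$. Since $\sum_iu_i=0$, for any points $w,y_0,\dots,y_p$,
\begin{equation}\label{eq:span}
\sum_iu_i\cdot(y_i-w)\leq U\diam\{y_0,\dots,y_p\}.
\end{equation}
Set $s_0=\lceil Uk^2/\sigma\rceil$ and $a=1+2\beta(U/\sigma+1)$, so that $ak^2\geq k^2+2\beta s_0$. Let $j_*\geq1$ be the step of the faults and $I=[j_*,j_*+s_0]$, with $I=\emptyset$ if there are none. The chains of parents built below stay within $bk^2+\beta Q$ of $z$. Each of their points at a step $j\geq1$ is therefore either a fault or has parents of every type.

\smallskip\noindent\emph{Step 1.} There is a constant $C_1$ with the following property. Given $i$, steps $j'\leq j$ outside $I$, and $y\in\xi_j$, there is $y'\in\xi_{j'}$ with
\begin{equation}\label{eq:chain}
|y'-y|\leq\beta_k(j-j'),\qquad u_i\cdot(y'-y)\geq\sigma_{i,k}(j-j')-C_1k^2 .
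\end{equation}
If $I$ does not lie between $j'$ and $j$, follow $i$-parents. Otherwise, follow $i$-parents down to step $j_*+s_0+1$. From that point, for each $l$, follow $l$-parents down to step $j_*$. By \eqref{eq:span}, the endpoints form a set of diameter at least $\sigma(s_0+1)/U>k^2$, so one of them is not a fault. Continue from it to step $j_*-1$, and then follow $i$-parents again. At most $s_0+2$ moves are not of type $i$, which gives \eqref{eq:chain}.

\smallskip\noindent\emph{Step 2.} Let $s_1=\lceil C_2k^2\rceil$, with $C_2$ so large that $s_1>s_0$ and
\[
\sigma s_1-(p+1)C_1k^2>Uak^2 .
\]
Set $b=a+5+2\beta(C_2+1)$. We claim that if $s\in\{s_1,2s_1\}\setminus I$ and $w\in\xi_s$, then $\xi_0^+$ contains a point within distance one of $w$.

Apply Step 1 with $j=s$, $j'=0$ and each $i$. We obtain $y_0,\dots,y_p\in\xi_0$ within distance $2\beta s_1$ of $w$. By \eqref{eq:span} they form a set of diameter larger than $ak^2$. In our units $\bb L_{k+1}$ has mesh one, and $2\beta s_1+1\leq bk^2$. So a point of $\bb L_{k+1}$ nearest to $w$ belongs to $\xi_0^+$. This proves the claim, and (i).

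\smallskip\noindent\emph{Step 3.} If $z\in\xi_Q^+$, there are $y,y'\in\xi_Q\cap B(z,bk^2)$ with $|y-y'|>ak^2$. If $Q\notin I$, set $j_1=Q$ and $w_1=y$. If $Q\in I$, follow parents from both points down to step $j_*$. The two endpoints are more than $k^2$ apart, so one of them is not a fault. Let $w_1$ be a parent of it and $j_1=j_*-1$. In both cases
\[
j_1\notin I,\qquad Q-j_1\leq s_0+1,\qquad w_1\in\xi_{j_1},\qquad|w_1-z|\leq bk^2+\beta_k(Q-j_1).
\]
Step 1 with $j'=0$ now gives (ii).

For (iii), note that $j_1\geq2s_1$ and that one of $s_1$, $2s_1$ lies outside $I$. Use Step 1 to descend from $w_1$ to that step in the direction $i$, and then use Step 2. We find $z'\in\xi_0^+$ with
\[
|z'-z|\leq\beta_kQ+C_3k^2,\qquad u_i\cdot(z'-z)\geq\sigma_{i,k}Q-C_3k^2 .
\]
For large $k$ we have $C_3k^2/Q\leq k^{-1/2}-(k+1)^{-1/2}$. Hence $z'$ is an $i$-parent of $z$ at level $k+1$.
\end{proof}

The next statement is the finite size criterion. The Lieb--Robinson constant only affects the level from which it applies.

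\begin{proposition}\label{pro:step}
Given upper bounds for the range and the coupling, there is $k_*$, independent of $k_0$ and $\Delta_{k_0}$, such that for $k\geq\max\{k_0,k_*\}$ the bound $e_k\leq\epsilon_k$ implies $e_{k+1}<\epsilon_{k+1}$.
\end{proposition}

\begin{proof}
We first show that distant failures are almost independent. Let $|y_1-y_2|>k^2T_k$ and $t\leq2T_k$. For $l=1,2$, let $A_l$, $B_l$ be projections localized in $B(y_l,3\beta T_k)$ with $N_t(A_l,B_l)\leq\epsilon_k$. Put $\Lambda_l=B(y_l,k^2T_k/3)$. For $k\geq k_*$ no term of the generator meets both $\Lambda_1$ and $\Lambda_2$. Moreover, by Lemma~\ref{lem:LR}, replacing $\mc P_t(B_l)$ with $\mc P_t^{\Lambda_l}(B_l)$, or $\mc P_t(B_1B_2)$ with $\mc P_t^{\Lambda_1}(B_1)\otimes\mc P_t^{\Lambda_2}(B_2)$, costs at most
\begin{equation}\label{eq:zeta}
2v\,(6\beta T_k+1)^d\,e^{2vT_k-(k^2/3-3\beta)T_k}\leq e^{-T_k}\leq\epsilon_k^4 .
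\end{equation}
Therefore $N_t(A_1A_2,B_1B_2)^2\leq(\epsilon_k^2+\epsilon_k^4)^2+\epsilon_k^4$, and so
\begin{equation}\label{eq:two}
N_t(A_1A_2,B_1B_2)\leq3\epsilon_k^2 .
\end{equation}

A history that is not tame has faults at two different steps, or two faults at the same step at distance larger than $k^2T_k$. In both cases it contributes at most $3\epsilon_k^2$ to \eqref{eq:sum}. We now bound the terms of $e_{k+1}$.

If $T_{k+1}\leq t\leq2T_{k+1}$, take $Q=(k+1)^4$. By Lemma~\ref{lem:hist}(iii), no tame history appears in the bound \eqref{eq:sum} for $N_t(G^{k+1}_{z,i},\Pi^{k+1}_z)$.

If $T_k\leq t\leq T_{k+1}$, take $Q=\lfloor t/T_k\rfloor$. By Lemma~\ref{lem:hist}(ii), a tame history with $z\in\xi_Q^+$ requires an initial defect in $B(z,2\beta T_{k+1})$. So none appears in the bound for $N_t(G^{k+1}_z,\Pi^{k+1}_z)$.

If $t\leq T_k$, bound $\Pi_z^{k+1}$ by the sum of $\Pi^k_y\Pi^k_{y'}$ over the pairs in $B(z,bk^2T_k)$ with $|y-y'|>ak^2T_k$. There are fewer than $\Xi_k$ pairs, and for each of them $G^{k+1}_z\leq G^k_yG^k_{y'}$, so \eqref{eq:two} applies.

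Altogether $e_{k+1}\leq3\,\Xi_k\epsilon_k^2$. For large $k$ this is less than $\epsilon_k^{3/2}=\epsilon_{k+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
Choose $k_0$ large, with $\epsilon_{k_0}\leq\eta$ and $k_0$ at least the value of $k_*$ that corresponds to $\mc T$. Let $\mathfrak E$ be the class \eqref{eq:E}.

\smallskip\noindent\emph{Step 1. If $\Delta=\Delta_{k_0}$ is large, then $\mc T\in\mathfrak E$.}

For projections in $\mc D$, the square of $N_t(A,B)$ is the largest probability that $\omega_t\in B$, over $\omega_0\in A$. If $z\in D_{k_0}$ at time $t$, there is a defect $x$ within distance $\Delta$ of $z$. Let $y$ be the initial defect given by Lemma~\ref{lem:base} with $T=T_{k_0}$. It lies in $B(z,2\beta T)$. A nearest point $z'\in\bb L_{k_0}$ to $y$ belongs to $D_{k_0}$ at time zero. Since $\Delta=T/k_0^4$ and $\sigma_i<\nu\delta_{i,0}$, for $t\geq T$ and $k_0$ large the point $z'$ is an $i$-parent of $z$. Thus $e_{k_0}^2\leq C(2\Delta+1)^de^{-T/4}$, which is less than $\epsilon_{k_0}^2$ for large $\Delta$. Proposition~\ref{pro:step} gives the bounds at all higher levels.

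\smallskip\noindent\emph{Step 2. The class $\mathfrak E$ is open.}

Let $\mc L^{(j)}$ approximate $\mc L\in\mathfrak E$. The ranges and couplings are uniformly bounded, so one value $k_*\geq k_0$ serves for all $j$. By \eqref{eq:approx}, each $e_k$ computed for $\mc L^{(j)}$ converges to its value for $\mc L$. Hence, for large $j$, the finitely many strict inequalities with $k_0\leq k\leq k_*$ hold for $\mc L^{(j)}$. Proposition~\ref{pro:step} gives the others.

\smallskip\noindent\emph{Step 3. Defects stay rare.}

Let $\mc L\in\mathfrak E$ and let $\mu$ be defect free. Set $p_k(t)=\sup_z\mu\mc P_t(\Pi^k_z)^{1/2}$. For $t\leq T_k$ we have $p_k(t)\leq\epsilon_k$, by \eqref{eq:state}. For $T_k\leq t\leq2T_{k+1}$, use \eqref{eq:sum} with $Q=\lfloor t/T_k\rfloor$. A history with $\xi_0=\emptyset$ and $z\in\xi_Q$ has a fault, so $p_k(t)\leq\Xi_k\epsilon_k$.

For $t>2T_{k+1}$, let $G$ be the event that $D_{k+1}$ does not meet $B(z,T_k)$, a ball with at most $3^d$ points of $\bb L_{k+1}$. By Lemma~\ref{lem:hist}(i) and \eqref{eq:sum}, $N_{s_1T_k}(G,\Pi^k_z)\leq\Xi_k\epsilon_k$. Applying \eqref{eq:state} to the state at time $t-s_1T_k$, we get
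\[
p_k(t)\leq\Xi_k\epsilon_k+3^d\,p_{k+1}(t-s_1T_k).
\]
For $k\geq k_0$ we have $\Xi_k\epsilon_k+3^d\epsilon_{k+1}^{1/2}\leq\epsilon_k^{1/2}$. On any bounded time interval, downward induction on $k$ therefore yields $p_k(t)\leq\epsilon_k^{1/2}$ for all $k\geq k_0$. Finally, $\Pi_x\leq\Pi_z^{k_0}$ when $|z-x|\leq\Delta$. Hence $\mu\mc P_t(\Pi_x)\leq\epsilon_{k_0}\leq\eta$.
\end{proof}

\subsection{Density of Hamiltonian interactions}

We write $\Ad_U(f)=UfU^*$.

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
We replace the periodic generator in $\mathfrak C$ four times by a late term of an approximating sequence. Each replacement stays in $\mathfrak C$, and all choices are made periodically. At each step, the algebra obtained so far is again called $\mc A$.

\smallskip\noindent\emph{Step 1. Channels at Poisson times.}

We have $\lambda(e^{L_X/\lambda}-\id)\to L_X$ as $\lambda\to\infty$. So $\mathfrak C$ contains a periodic generator
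\[
\lambda\sum_j(\Phi_j-\id),\qquad\Phi_j(f)=\sum_{l=1}^{l_0}K_{j,l}^*fK_{j,l},
\]
where the $\Phi_j$ are unital and have supports of bounded diameter.

\smallskip\noindent\emph{Step 2. Refrigerators.} We show that $\mathfrak C$ contains a periodic generator
\begin{equation}\label{eq:ru}
\kappa\mc L_0+\sum_j\lambda_j\big(\Ad_{U_j}+\Ad_{U_j^*}-2\,\id\big),
\end{equation}
with $\kappa,\lambda_j>0$ and local unitaries $U_j$.

Let $\Gamma$ be a large integer. For each $j$, add $\Gamma^5$ qudits at one site of the support of $\Phi_j$, and call them the $j$-th refrigerator. Let each of these qudits evolve by $\Gamma^{-1}L_0+\Gamma(E-\id)$, where $E=\tr(\cdot)\ind$. At time $t$ this evolution is $e^{-\Gamma t}e^{tL_0/\Gamma}$ plus a multiple of a channel that ignores its input. It therefore has a unique stationary density matrix $\varrho$. In cb norm, it is within $2e^{-\Gamma t}$ of the channel that prepares $\varrho$.

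Stationarity reads $\varrho=\ind/n+\Gamma^{-2}L_0^\dagger\varrho$. The matrix $\chi=L_0^\dagger(\ind)$ is self-adjoint, traceless and, by assumption, nonzero. Hence $\Tr(\chi\varrho)\geq2c\,\Gamma^{-2}$ for some $c>0$ and all large $\Gamma$. Let $S$ be the spectral projection on $[c\,\Gamma^{-2},\infty)$ of the average of $\chi$ over a refrigerator. By Chebyshev's inequality,
\[
\varrho^{\otimes\Gamma^5}(\ind-S)\leq C/\Gamma,\qquad\tr S\leq C/\Gamma .
\]
By the second bound, for large $\Gamma$ there are operators $S_1,\dots,S_{l_0}$ on the refrigerator with $S_l^*S_{l'}=\delta_{l,l'}S$ and $SS_l=0$. Set
\[
V_j=\sum_lK_{j,l}\otimes S_l,\qquad U_j=V_j+V_j^*+\ind-V_j^*V_j-V_jV_j^* .
\]
Then $V_j^*V_j=\ind\otimes S$ and $V_j^2=0$, so $U_j$ is a self-adjoint unitary with $U_j(\ind\otimes S)=V_j$. Moreover $V_j^*(f\otimes\ind)V_j=\Phi_j(f)\otimes S$. By the first bound, the partial expectation of $\Ad_{U_j}(f\otimes\ind)$ in the state $\varrho^{\otimes\Gamma^5}$ equals $\Phi_j(f)$ up to $O(\Gamma^{-1/2})\|f\|$, for all $f\in\mc A$.

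Consider the generator
\begin{equation}\label{eq:fridge}
\Gamma^{-1}\mc L_0+\Gamma\sum_{y}(E_y-\id)+\lambda\sum_j(\Ad_{U_j}-\id),
\end{equation}
where $y$ runs over the qudits of the refrigerators. Its coupling is bounded uniformly in $\Gamma$. In a fixed box, expand its semigroup over the Poisson times at which the $U_j$ act. With probability tending to one, the times in $[0,T]$ are at least $\Gamma^{-1/2}$ apart from each other and from zero. Over such an interval the refrigerators are reset to $\varrho^{\otimes\Gamma^5}$, up to an error $O(\Gamma^5e^{-\sqrt\Gamma})$. Between Poisson times the original qudits change by $O(1/\Gamma)$. Thus \eqref{eq:fridge} approximates the generator of Step 1.

Finally, $E_y$ is the average of the conjugations by the Weyl operators of the qudit $y$. This family is closed under inverses up to phases, so \eqref{eq:fridge} has the form \eqref{eq:ru}.

\smallskip\noindent\emph{Step 3. Triggers.}

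Fix \eqref{eq:ru} in $\mathfrak C$. Take a basis $|0\rangle,\dots,|n-1\rangle$ of $H$ that diagonalizes $\chi$, and set
\[
w(s,s')=\langle s|L_0(|s'\rangle\langle s'|)|s\rangle,\qquad\bar w=\frac1n\sum_{s\neq s'}w(s,s') .
\]
The matrix $w$ has nonnegative off-diagonal entries and zero row sums. Its column sums are the eigenvalues of $\chi$. Since $\chi\neq0$, we have $\bar w>0$.

Let $q$ be a large power of $n$. For each $j$ we add a \emph{trigger} at one site of the support of $U_j$. It consists of $\log_nq$ qudits, read as an integer modulo $q$, and of $M_j=\lfloor q\lambda_j/(\kappa\bar w)\rfloor$ further qudits. Let $P_j$ be the diagonal projection on which the integer plus the labels of the $M_j$ qudits is zero modulo $q$. Then $\tr P_j=1/q$. Define
\[
c_j^0=\kappa\sum_y\tr\big((\ind-P_j)L^0_yP_j\big),\qquad c_j^1=\kappa\sum_y\tr\big(P_jL^0_y(\ind-P_j)\big),
\]
where $y$ runs over the trigger. All terms are nonnegative. Each of the $M_j$ qudits contributes exactly $\bar w/q$ to both sums, because any change of its label changes the total modulo $q$. Each of the other qudits contributes at most $C\tr P_j$. Hence $c_j^0,c_j^1\to\lambda_j$ as $q\to\infty$.

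Arrange the $U_j$ into finitely many layers of gates with disjoint supports. Let $\alpha$ be the circuit in which $U_j$ is replaced by the controlled gate $(\ind-P_j)+P_j\otimes U_j$. For a sequence $\theta$ of zeros and ones, let $\alpha_\theta$ be the circuit on $\mc A$ made of the gates $U_j$ with $\theta_j=1$. Let $P_\theta$ be the event that each $P_j$ takes the value $\theta_j$. Let $\bb E$ be the normalized partial trace over the triggers. For local $f\in\mc A$ and a local operator $Y$ on the triggers,
\[
\alpha(f)=\sum_\theta P_\theta\otimes\alpha_\theta(f),\qquad\bb E\,\alpha^{-1}(Y\otimes f)=\sum_\theta\tr(P_\theta Y)\,\alpha_\theta^{-1}(f),
\]
where only finitely many coordinates of $\theta$ matter. Using $L^0_y\ind=0$, we find that the restriction of $\bb E\,\alpha^{-1}\kappa\mc L_0\,\alpha$ to $\mc A$ is
\begin{equation}\label{eq:M}
\mc M=\kappa\sum_{y}\big\langle\alpha_\theta^{-1}L^0_y\alpha_\theta\big\rangle+\sum_j\sum_{s=0,1}c^s_j\,\big\langle\alpha_{\theta^{j,s}}^{-1}\,\alpha_{\theta^{j,1-s}}-\id\big\rangle .
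\end{equation}
Here $y$ runs over the qudits of $\mc A$, the brackets average over independent Bernoulli variables $\theta_j$ of mean $1/q$, and $\theta^{j,s}$ is $\theta$ with the $j$-th coordinate set to $s$.

Each term in \eqref{eq:M} is a Lindblad generator, with range and norm bounded uniformly in $q$. With probability $1-O(1/q)$, all the other coordinates of $\theta$ on which the term depends vanish. In that case $\alpha_\theta^{-1}L^0_y\alpha_\theta=L^0_y$, and the product of circuits in the last sum is $\Ad_{U_j}$ for $s=0$ and $\Ad_{U_j^*}$ for $s=1$. So the terms of $\mc M$ converge to those of \eqref{eq:ru} as $q\to\infty$. We fix $q$ such that $\mc M\in\mathfrak C$.

\smallskip\noindent\emph{Step 4. Strong coupling.}

At each site $x$, add a second copy of the trigger qudits located there, on which $\alpha$ acts trivially. Let $h_x$ act on the triggers at $x$ and on their copies, with a basis of maximally entangled eigenvectors. Set $\mc H=\sum_xh_x$ and consider
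\[
\mc Z_g=ig[\mc H,\,\cdot\,]+\alpha^{-1}\kappa\mc L_0\,\alpha .
\]
This is the generator in the statement. Its range and coupling do not depend on $g$.

We choose the eigenvalues of the $h_x$ generic and periodic, with a period larger than the range of $\alpha^{-1}\mc L_0\alpha$. Then, for the support $X$ of each term $L_X$ of $\alpha^{-1}\kappa\mc L_0\,\alpha$, the operator $\sum_{x\in X}h_x$ has simple spectrum on the triggers in $X$ and their copies. For $f\in\mc A$, the operator $L_Xf$ acts trivially on all the copies and on the triggers outside $X$. Every eigenvector of $\sum_{x\in X}h_x$ has maximally mixed marginal on the triggers. It follows that the time average of $L_Xf$ under the flow of $\mc H$ is $\bb EL_Xf$.

Now restrict all generators to a fixed box, and let $f_t=e^{t\mc M}f$. Then $[\mc H,f_t]=0$, and $(\mc Z_g-\mc M)f_t$ does not depend on $g$ and has zero time average. In finite dimension it can thus be written as $i[\mc H,Y_t]$, with $Y_t$ a fixed linear function of $f_t$. The corrected observable $\tilde f_t=f_t-Y_t/g$ satisfies
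\[
\partial_t\tilde f_t=\mc Z_g\tilde f_t+O(1/g)\|f\| .
\]
Since $e^{t\mc Z_g}$ is a contraction, $\|e^{t\mc Z_g}f-f_t\|=O((1+t)/g)\|f\|$. Hence $\mc Z_g$ approximates $\mc M$ along every sequence $g\to\infty$, and so it lies in $\mathfrak C$ for all large $g$.
\end{proof}

\subsection{The dichotomy}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(ii) Let $\mc T$ be Toom's rule. Let $\mathfrak C$ be the intersection, over $s=1,\dots,n$, of the classes that Theorem~\ref{thm:stab} provides for the defects $\ind-|s\rangle\langle s|_x$. Apply Theorem~\ref{thm:dense}. The terms $\alpha(h_x)$ commute. Dividing the generator by $\kappa$ and merging period cells brings it to the form \eqref{eq:model}, with $\mc K$ translation covariant.

Set $F_s=\alpha(|s\rangle\langle s|_0)$. Let $\mu_s$ be a state in which $\alpha(|s\rangle\langle s|_x)$ has expectation one for every $x$. Then $\mu_s\mc P_t(F_s)\geq1-\eta$ for all $t$. Any weak$^*$ limit point $\pi_s$ of $T^{-1}\int_0^T\mu_s\mc P_t\,dt$ is stationary and satisfies the same bound. Conjugation by $\alpha$ increases the range and the size of a perturbation by bounded amounts. Since $\mathfrak C$ is open, the last assertion follows.

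\smallskip
(i) We follow the entropy method of \cite{MSW}. We use the following logarithmic Sobolev inequality, proved there for tensor powers of the depolarizing semigroup. There is $c_n>0$ such that, for a density matrix $\varrho$ on any finite number of qudits,
\[
\sum_y\|\sqrt\varrho-E_y\sqrt\varrho\|_2^2\geq c_n\,S(\varrho\,|\tr).
\]
Here $\|\cdot\|_2$ is the Hilbert--Schmidt norm, $E_y$ is the normalized partial trace over $y$, and $S(\cdot\,|\tr)$ is the entropy relative to the tracial state.

Let $\varrho_t$ evolve in a finite set $\Lambda$. By continuity we may take it faithful, with eigenvalues $p_s$ and eigenvectors $\psi_s$. Put $w_{s,s'}=\sum_{y,j}|\langle\psi_{s'},\ell_{y,j}\psi_s\rangle|^2$. Unitality gives $\sum_{s,s'}w_{s,s'}(p_s-p_{s'})=0$. The Hamiltonian does not change the entropy. Using $p\log(p/p')-p+p'\geq(\sqrt p-\sqrt{p'})^2$, we obtain
\[
-\frac{d}{dt}S(\varrho_t|\tr)=2\sum_{s,s'}w_{s,s'}\,p_s\log\frac{p_s}{p_{s'}}\geq2\sum_{y,j}\big\|[\ell_{y,j},\sqrt{\varrho_t}]\big\|_2^2 .
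\]
The last norms are unchanged if $\ell_{y,j}$ is replaced by its adjoint. By irreducibility, the right-hand side is at least $c\sum_y\|\sqrt{\varrho_t}-E_y\sqrt{\varrho_t}\|_2^2$. Hence $S(\varrho_t|\tr)\leq C|\Lambda|e^{-c't}$, where $c'>0$ depends only on $L_0$. Take for $\Lambda$ the neighbourhood of $X$ of radius $(v+1)t$. Pinsker's inequality and Lemma~\ref{lem:LR} give the claim for any $\gamma<\min\{1,c'/2\}$.
\end{proof}

\section{Noisy qudits: examples}

\subsection{Toom's rule with coherent perturbations}

Let $d\geq2$, $n=2$, and let $\mc T$ be the generator of Toom's rule from Section~\ref{sec:dec}. Let $\mc V$ be any finite range generator, for instance that of a transverse field or of the $XYZ$ Hamiltonian. By Theorem~\ref{thm:stab}, for small $\epsilon>0$ the generator $\mc T+\epsilon\mc V$ has two stationary states, whose magnetizations tend to $+1$ and $-1$ as $\epsilon\to0$. The perturbation need not be periodic or invariant under spin flip, and it need not preserve the diagonal algebra.

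\subsection{Thermal noise and spontaneous emission}

For a qubit, take the jump operators $\sqrt{\gamma_\downarrow}\,\sigma^-$ and $\sqrt{\gamma_\uparrow}\,\sigma^+$, with $\gamma_\downarrow+\gamma_\uparrow>0$. This noise is irreducible. It is unital exactly when $\gamma_\downarrow=\gamma_\uparrow$. In dimension $d\geq2$, non-uniqueness is therefore possible at every finite temperature, including the case $\gamma_\uparrow=0$ of spontaneous emission. It is impossible at infinite temperature.

More generally, let $L_0$ satisfy the hypotheses of \cite{BDPP}, with a stationary state different from the trace. Let $\mc K$ be the Hamiltonian of Theorem~\ref{thm:main}(ii). Then $\mc L_g$ is exponentially ergodic for small $g$, by \cite{BDPP}, and has several stationary states for all large $g$. So the smallness assumption of \cite{BDPP} on Hamiltonian interactions cannot be dropped for any such noise.

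The $XYZ$ model treated in \cite{BDPP} has jump operators proportional to the first two Pauli matrices. This noise is unital and irreducible. By Theorem~\ref{thm:main}(i), that model is ergodic for all values of the couplings.

\section{Quantum memories}

\subsection{The four-dimensional toric code and its decoder}

Let $d=4$. We use the toric code of \cite{DKLP}, with coefficients in $\bb Z_n$. There is one qudit on each plaquette, assigned to its lowest corner, hence six per site. For a 2-chain $c$, let $X^c$ and $Z^c$ be the corresponding products of shift and clock operators. The checks are $Z^{c}$ with $c$ the coboundary of an edge, and $X^{c}$ with $c$ the boundary of a cube. They generate a commutative algebra $\mc D$.

The eigenvalues of the edge checks form a 1-cycle $s$, which $X^c$ changes by $\partial c$. The eigenvalues of the cube checks form a 1-cycle $s'$ of the dual lattice, on which the operators $Z^c$ act in the same way. We identify the dual lattice with $\bb Z^4$ by a shift. A site is a defect if it is an endpoint of an edge of $s$ or of $s'$.

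The map $\Phi_x$ is a version of the sweep rule of \cite{KP}. It measures $s$ on the edges at $x$. If all the occupied ones have the form $(x,x+\mathrm e_l)$, let $j$ be the first occupied direction. For each other occupied direction $l$, apply the power of $X$, on the plaquette at $x$ spanned by $\mathrm e_j$ and $\mathrm e_l$, that empties the edge $(x,x+\mathrm e_l)$. Since $s$ is a cycle, the edge $(x,x+\mathrm e_j)$ is emptied too. Then do the same for $s'$.

This is a local decoder, with $u_i=\mathrm e_i$ for $i=1,\dots,4$ and $u_0=-\sum_i\mathrm e_i$. A new defect has the form $x+\mathrm e_j+\mathrm e_l$, where $x+\mathrm e_j$ and $x+\mathrm e_l$ were already defects, and this gives (D1). A defect survives the update at $x$ only if some edge $(x-\mathrm e_l,x)$ is occupied, and this gives (D2).

\subsection{Main result}

A periodic finite range generator defines a dynamics on the torus of side $L$, for $L$ a multiple of the period. We call it a \emph{quantum memory} if there is $c>0$ such that the following holds for all large $L$. The Hilbert space of the torus factorizes as $H^{\otimes6}\otimes H'$, and there is a state $\mu'$ on $H'$ such that
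\[
\big|(\mu\otimes\mu')\mc P_t(O\otimes\ind)-\mu(O)\big|\leq\frac{\|O\|}{\tau_L}\qquad\text{for }t\leq\tau_L:=\exp\big(L^{c/\log\log L}\big),
\]
for every state $\mu$ and every observable $O$ on $H^{\otimes6}$.

\begin{theorem}\label{thm:mem}
Let $d=4$.
\begin{enumerate}[(i)]
\item For each $R$ there is $\epsilon>0$ such that every periodic $(\epsilon,R)$-perturbation of the above decoder is a quantum memory.
\item For every non-unital noise there are a spin system and a translation covariant finite range Hamiltonian with commuting terms such that $\mc L_g$ is a quantum memory for all large $g$. For each such $g$, the same holds for all sufficiently small periodic perturbations of a given range.
\end{enumerate}
\end{theorem}

For a unital irreducible noise, by contrast, the proof of Theorem~\ref{thm:main}(i) shows that all information on the torus is lost in a time $O(\log L)$.

\subsection{Conservation of the logical observables}

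We keep the notation of Section~\ref{sec:stab}.

\begin{lemma}\label{lem:conn}
Let $Y$ be a connected set of defects with $\diam Y\geq T_k$. Then every $z\in\bb L_k$ with $\dist(z,Y)\leq\Delta_k$ belongs to $D_k$.
\end{lemma}

\begin{proof}
For $k=k_0$ this is the definition. Assume it for $k$, and let $\diam Y\geq T_{k+1}$. Take $z\in\bb L_{k+1}$ and $x\in Y$ with $|x-z|\leq T_k$. By connectedness there is $x'\in Y$ with $|x-x'|=\lceil(ak^2+2)T_k\rceil$. The points of $\bb L_k$ nearest to $x$ and to $x'$ belong to $D_k$. They are more than $ak^2T_k$ apart and lie in $B(z,bk^2T_k)$, because $b\geq a+5$. So $z\in D_{k+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mem}]
Being a quantum memory is not affected by periodic circuits, by a change of the time unit, or by merging sites. By Theorems~\ref{thm:stab} and~\ref{thm:dense}, it suffices to show that every periodic generator in the class \eqref{eq:E} is a quantum memory. Constants may now depend on this generator.

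\smallskip\noindent\emph{Step 1. The syndrome has no large components.}

Let $K$ be the largest integer with $K^2T_K\leq L$. Then $K\geq c\log L/\log\log L$, and so $\epsilon_K\leq\exp(-L^{c'/\log\log L})$. We lift configurations on the torus to periodic configurations on $\bb Z^4$. Balls of radius $K^2T_K/3$ embed in the torus. By Lemma~\ref{lem:LR} and \eqref{eq:zeta}, the value of $e_K$ for the dynamics on the torus is at most $2\epsilon_K$.

Let $G$ be the event $D_K=\emptyset$. Its complement is the union of at most $L^4$ distinct events $\Pi^K_z$. Hence $N_t(G,\ind-G)\leq2L^4\epsilon_K$ for $T_K\leq t\leq2T_K$. Let $\mu_0$ be a defect free state. For $t\leq T_K$ we use the second supremum in \eqref{eq:ek}, and for larger $t$ we iterate \eqref{eq:state}. We obtain
\begin{equation}\label{eq:G}
\mu_0\mc P_t(\ind-G)^{1/2}\leq2(1+t)L^4\epsilon_K,\qquad t\geq0 .
\end{equation}
By Lemma~\ref{lem:conn}, on $G$ all connected components of $s$ and $s'$ have diameter less than $T_K\leq L/K^2$.

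\smallskip\noindent\emph{Step 2. The factorization.}

The code space, where $s=s'=0$, has dimension $n^6$, and we identify it with $H^{\otimes6}$. For each connected cycle of diameter less than $L/10$, fix a 2-chain that fills it within its bounding box. If all components of $s$ are of this kind, let $c(s)$ be the sum of their fillings. For the other syndromes, let $c(s)$ be any chain with boundary $s$. Define $c'(s')$ in the same way on the dual lattice. The map
\[
\psi\otimes|s,s'\rangle\mapsto X^{c(s)}Z^{c'(s')}\psi
\]
gives the factorization, with any additional qudits included in $H'$. For $\mu'$ we take a state with $s=s'=0$, so that $\mu_0=\mu\otimes\mu'$ is defect free.

Let $c$ be a 2-chain of bounded diameter, and let $(s,s')$ belong to $G$. The cycles $s$ and $s+\partial c$ have the same components, except for those that touch $c$. These lie within distance $L/K^2+C$ of a single point. For large $L$, the cycle $c(s)+c-c(s+\partial c)$ is therefore supported in a box that does not wind around the torus, so it is a boundary. Boundaries act trivially on the code space. It follows that, on the range of $G$, the operator $X^c$ acts only on $H'$. The same argument applies to $Z^c$ and to products of the two. Thus
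\[
[f,O\otimes\ind]\,G=0
\]
for every operator $f$ whose support has diameter at most the range of the generator.

\smallskip\noindent\emph{Step 3. Conclusion.}

Each term $L_X(O\otimes\ind)$ is a sum of products $f'[f,O\otimes\ind]$ and $[f,O\otimes\ind]f'$, with $f$ localized in $X$. By Step 2 and its adjoint, $G\,L_X(O\otimes\ind)\,G=0$. The Cauchy--Schwarz inequality and \eqref{eq:G} then give
\[
\Big|\frac{d}{dt}\,\mu_0\mc P_t(O\otimes\ind)\Big|\leq CL^4\,\|O\|\;\mu_0\mc P_t(\ind-G)^{1/2}\leq CL^8(1+t)\,\epsilon_K\|O\| .
\]
For $t\leq\epsilon_K^{-1/4}$ the total change is at most $CL^8\epsilon_K^{1/2}\|O\|$. For large $L$ this is at most $\epsilon_K^{1/4}\|O\|$, which proves the claim.
\end{proof}

\end{document}
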